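# Proximity in integer programming is independent of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\ell_\infty$-distance between optimal solutions of an integer program with integral constraints and of its linear relaxation is bounded by a function of the largest subdeterminant alone. This proves the conjecture of Paat, Weismantel and Weltge for integer versus linear programs. The same bound holds for Graver basis elements and for the width of lattice-free polyhedra. We also show that the mixed-integer form of the conjecture is false.

## 1. Introduction

### Previous results

Consider $\max\{c^\top x: Ax\le b\}$ in $n$ variables, where $A$ is integral and all its subdeterminants are at most $\Delta$ in absolute value. Cook, Gerards, Schrijver and Tardos [4] showed in 1986 that every optimal fractional solution is within $\ell_\infty$-distance $n\Delta$ of an optimal integer solution, if one exists. This is tight for rational $b$.

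For integral $b$, Paat, Weismantel and Weltge [10] conjectured a bound depending only on $\Delta$. They conjectured it for any two choices of the set of integer variables.

The best general bounds so far grow with the size of the program.

* Celaya, Kuhlmann, Paat and Weismantel [3] proved the proximity bound $\frac{4n+2}{9}\Delta$ for optimal vertices. They proved a bound of the same order for the width of lattice-free polyhedra, and left open whether that width is bounded in terms of the maximal minors alone.
* For standard form with $m$ equations and maximal minors at most $\Delta$, the worst-case proximity lies between $\Delta-1$ and $\frac{4(m+\Delta-1)+2}{9}\Delta$. Kuhlmann and Xu [8] (November 2026) determine it for $m\le2$, and state that it is open whether it depends on $m$.

Dimension-free bounds were known in special cases:

* $\Delta\le 2$ [12, 10], and more generally maximal minors in $\{0,\pm k,\pm2k\}$ [9, 3];
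* corner polyhedra [1];
* totally unimodular matrices with boundedly many extra rows [2];
* for the width, simplices and certain pyramids [6].

### New results

Bounds on minors always refer to absolute values.

**Theorem 1.** *There is a computable function $f$ such that the following hold for every integer $\Delta\ge1$, every $A\in\mathbb Z^{m\times n}$ and every $b\in\mathbb Z^m$. In the proximity statements, assume that the linear and the integer program have optimal solutions.*

**(a)** *Suppose that all minors of $A$ are at most $\Delta$. Consider $\max\{c^\top x:Ax\le b\}$ over $\mathbb R^n$ and over $\mathbb Z^n$. Every optimal solution of either program has $\ell_\infty$-distance less than $f(\Delta)$ from an optimal solution of the other.*

**(b)** *Suppose that $A$ has rank $m$ and its $m\times m$ minors are at most $\Delta$. Then the same holds for $\max\{c^\top x:Ax=b,\ l\le x\le u\}$, where the bounds are integral or infinite. Moreover, every Graver basis element $g$ of $A$ satisfies $\|g\|_\infty<f(\Delta)$.*

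**(c)** *Suppose that $A$ has rank $n$ and its $n\times n$ minors are at most $\Delta$. If $\{x:Ax\le b\}$ is nonempty and contains no integer point, then its width along some nonzero row of $A$ is less than $f(\Delta)$.*

**Proposition 2.** *For every $k$ there is an integral system in $2k+1$ variables with $\Delta=2$, an objective, and a set of integer variables with the following property. Every mixed-integer optimum has distance at least $k$ from every fractional optimum and from every pure integer optimum.*

So the conjecture of [10] is true for integer versus linear programs and false in general. Our $f$ comes from Ramsey's theorem and is enormous. Whether $f$ can be linear, as suggested in [10], remains open.

### Method

Our objective-free formulation follows the proximity theorem of Cslovjecsek, Eisenbrand, Pilipczuk, Venzin and Weismantel [5] for stochastic integer programs, which builds on Klein [7]. They discard the objective and look for one short integer kernel vector conformal to a long fractional one. Their bound does not depend on the number of blocks because the blocks interact only through a space of bounded dimension, where nearly equal sums can be turned into exactly equal subsums.

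Our matrices have no given block structure. There are three steps, the last of which resembles this block argument.

1. We find a set of coordinates, the *terminals*, on which the normalized fractional vector has bounded total weight. Once the terminals are suitably rounded, everything else can be rounded (Sections 5 and 6).
2. A random pricing argument reduces the rounding of the terminals to the case where they determine all other coordinates (Section 4).
3. In that case, Ramsey's theorem gives many blocks whose interaction is totally unimodular, up to a sum in bounded dimension. We make that sum nearly correct, and then exactly correct (Section 3).

The proofs use only Ramsey's theorem and textbook results on linear and integer programming [11].

## 2. Preliminaries

For $x\in\mathbb R^E$ and $S\subseteq E$, write $x_S$ for the restriction and $x(S)=\sum_{i\in S}x_i$. A vector $y$ *conforms* to $x$ if $y_i\ne0$ implies $x_iy_i>0$. Write $y\sqsubseteq x$ if in addition $|y_i|\le|x_i|$ for all $i$. The Graver basis of $A$ consists of the $\sqsubseteq$-minimal nonzero integer vectors in $\ker A$.

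Let $W\subseteq\mathbb R^E$ be a rational subspace, and let $W_+$ be its set of nonnegative vectors. Write $W=\ker A$, where the rows of $A$ form a basis of the lattice $W^\perp\cap\mathbb Z^E$. Let $\Delta(W)$ be the largest absolute maximal minor of $A$, or $1$ if $A$ has no rows. We call $W$ *$\Delta$-modular* if $\Delta(W)\le\Delta$.

By the duality of maximal minors, $\Delta(W)=\Delta(W^\perp)$. In particular, the kernel in Theorem 1(b) and the column space in Theorem 1(c) are $\Delta$-modular.

A *circuit* of $W$ is a primitive integer vector of $W$ with minimal nonempty support. A *cocircuit* is a circuit of $W^\perp$. For $H\subseteq E$ put
$$W|H=\{y_H: y\in W,\ y_{E\setminus H}=0\}.$$
Then $(W|H)^\perp=\{\pi_H:\pi\in W^\perp\}$.

We use four standard facts about a $\Delta$-modular space $W$.

* **(F1)** Every $x\in W$ is a positive combination of at most $\dim W$ circuits that conform to $x$. Circuits and cocircuits have entries of absolute value at most $\Delta$.
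* **(F2)** If $l,u$ are integral or infinite, every vertex of $\{y\in W:l\le y\le u\}$ lies in $\frac1\nu\mathbb Z^E$ for some positive integer $\nu\le\Delta$.
* **(F3)** Suppose that $y\mapsto y_{N_0}$ is an isomorphism $W\to\mathbb R^{N_0}$, and let $F\in\mathbb Q^{E\times N_0}$ be the matrix of its inverse. All minors of $F$ are at most $\Delta$, and $\nu F$ is integral for some positive integer $\nu\le\Delta$. The columns of $F$ fall into at most $\Delta$ classes modulo $\mathbb Z^E$.
* **(F4)** We have $\Delta(W|H)\le\Delta(W)$. If $E\setminus H$ is the support of a cocircuit $\sigma$, then $\Delta(W|H)\le\Delta(W)/\|\sigma\|_\infty$.

The first three follow from Carathéodory's theorem and Cramer's rule. In (F3), $\nu=|\det A_{E\setminus N_0}|$.

For (F4), choose the rows of $A$ to extend a basis of the lattice vectors that vanish on $H$. Then
$$A=\begin{pmatrix}A_1&*\\0&A_2\end{pmatrix},$$
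where $A_1,A_2$ have full row rank and $\ker A_1=W|H$. The product of maximal minors of $A_1$ and $A_2$ is a maximal minor of $A$. In the cocircuit case, $A_2=\pm\sigma_{E\setminus H}$.

Let $\langle x\rangle$ denote $x$ with every coordinate rounded away from zero. Theorem 1 will follow from this objective-free statement.

**Theorem 3.** *Let $W\subseteq\mathbb R^E$ be $\Delta$-modular, and let $\Lambda$ be a sublattice of index at most $\Delta$ in $W\cap\mathbb Z^E$. If $x\in W$ and $|x_e|\ge f(\Delta)$, then there is $y\in\Lambda$ with $y\sqsubseteq\langle x\rangle$ and $1\le|y_e|<f(\Delta)$.*

## 3. Rounding when the terminals determine everything

In the next lemma it is essential that $B$ does not depend on $C$.

**Lemma 4.** *For all positive integers $\Delta,r$ there is an integer $B$ such that for every positive integer $C$ there is an integer $M$ with the following property.*

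*Let $W\subseteq\mathbb R^E$ be $\Delta$-modular, let $e\in E$, and let $N\subseteq E$ be such that $y\mapsto y_N$ is injective on $W$. Let $t^1,\dots,t^M$ be nonnegative circuits with $t^k_e\ge1$ and $t^k(N)\le r$, whose supports are pairwise disjoint on $N$. Then there is an integral $y\in W_+$ with*
$$1\le y_e\le B,\qquad y(N)\le B,\qquad y\le\Big\lceil \frac1C\sum_{k}t^k\Big\rceil .$$

*Proof.* Put
$$\gamma=r^2\Delta^2,\qquad \ell=(4\gamma\Delta+1)^r,\qquad B=2^\ell r\Delta,\qquad s=2^\ell C .$$
Choose an integer $p\ge2$ with $2^p>\Delta(psr+1)^r$.

**Step 1: homogeneous blocks.** Choose $N_0\subseteq N$ such that $W\to\mathbb R^{N_0}$ is an isomorphism, and take $F,\nu$ from (F3). *Block $k$* is the set of columns $N_0\cap\operatorname{supp}t^k$, in some order. The blocks are nonempty and disjoint, and each has size at most $r$.

After passing to a subfamily by the pigeonhole principle, we may assume that:

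* all blocks have the same size $d\le r$;
* the restriction of $t^k$ to block $k$ is the same vector $\tau\in\mathbb Z^d$ for all $k$;
* columns in the same position of different blocks are congruent modulo $\mathbb Z^E$.

Let $f_{ik}\in\mathbb Q^d$ be the part of row $i$ of $F$ in block $k$. Then $f_{ik}\tau=t^k_i$. By (F3), the vectors $f_{ik}$ take at most $(2\Delta^2+1)^r$ values.

Colour each increasing tuple $(k_1,\dots,k_{ps+s})$ by the set of patterns
$$\{(f_{ik_1},\dots,f_{ik_{ps+s}}):i\in E\}.$$
The number of colours depends only on $\Delta,r,C$. If $M$ is large enough, Ramsey's theorem gives index sets $P<I_1<\dots<I_p$ with
$$|P|=ps(2\Delta^2+1)^r,\qquad |I_1|=\dots=|I_p|=s,$$
such that all tuples from their union have the same colour. Discard the other indices, and call the last index of $P$ "$0$".

For each row $i$, choose a value $g_i$ that $f_{ik}$ takes for at least $ps$ indices $k\in P$. These $ps$ indices, followed by $I_1$, form a tuple. Compare it with the tuple formed by $I_b$ and the $ps$ indices immediately before $I_b$. The two colours agree, so we obtain:

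> **(H)** For every $i\in E$ and $1\le b\le p$ there is a row $i(b)\in E$ that equals $g_i$ on each block in $\{0\}\cup I_1\cup\dots\cup I_{b-1}$, and whose entries on $I_b$ are the entries of row $i$ on $I_1$.

Let $G$ be the matrix with rows $g_i$. Let $T$ be the matrix with rows $(f_{ik}-g_i)_{k\in I_1}$. Let $F_1$ consist of the columns of $F$ in the blocks of $I_1$. For $z=(z_k)_{k\in I_1}$ with $z_k\in\mathbb R^d$, write $\Sigma z=\sum_kz_k$. Then
$$F_1z=Tz+G\,\Sigma z. \tag{1}$$

Each $g_i$ equals some $f_{ik}$, so $T$ and $G\tau$ are integral. A row $i$ indexed by an element of a block in $I_1$ has $g_i=0$. These rows form an identity submatrix of $T$.

**Step 2: $T$ is totally unimodular.** Suppose that an $a\times a$ submatrix $T'$ has $|\det T'|\ge2$. Note that $a\le sr$.

Build a $pa\times pa$ matrix as follows. Its rows are the rows $i(b)$, for $i$ a row of $T'$ and $1\le b\le p$. For each column of $T'$ and each $b$, take the corresponding column of $F$ in $I_b$ and subtract the column in the same position of block $0$.

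By (H), this matrix is block triangular with $p$ diagonal blocks equal to $T'$. Its determinant therefore has absolute value at least $2^p$.

Now expand the determinant multilinearly in the columns. A term that uses a column of block $0$ twice vanishes, so at most $(pa+1)^d$ terms remain. Each is zero or, up to sign, a minor of $F$. Hence $2^p\le\Delta(psr+1)^r$, contrary to the choice of $p$.

It follows that all circuits of $U=\operatorname{im}T$ have entries in $\{0,\pm1\}$.

**Step 3: if $Tz$ is a circuit of $U$, then $\|G\,\Sigma z\|_\infty\le r\Delta^2$.** Let $\Pi\subseteq\{1,\dots,d\}$ index a column basis of $G$. Consider the vectors $y\in W$ satisfying the following three conditions.

1. $y_{N_0}$ is supported on the positions $\Pi$ of block $0$ and on the blocks of $I_1$. Call these two parts $z'_0$ and $z'$.
2. $y_{i(2)}=0$ for all $i\in E$.
3. $y_{i(1)}=0$ for all $i\notin\operatorname{supp}Tz$.

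By (H), condition 2 says that $Gz'_0=-G\,\Sigma z'$. For each $z'$ this has exactly one solution $z'_0$ supported on $\Pi$. For that solution, $y_{i(1)}=(Tz')_i$. Condition 3 then says that $z'$ is a multiple of $z$.

So these vectors form a line. The line is cut out of $W$ by setting coordinates to zero, and is therefore spanned by a circuit of $W$. Its point with $z'=z$ has an entry $\pm1$, because $z$ is a nonzero subvector of $Tz$. By (F1), all entries of this point have absolute value at most $\Delta$. Thus
$$\|G\,\Sigma z\|_\infty=\|Gz'_0\|_\infty\le r\Delta^2 .$$

**Step 4: approximate rounding.** For a pair $(w,q)$ with $w=Tz+qG\tau$, define the *defect*
$$\delta(w,q)=G(\Sigma z-q\tau).$$
It is linear in $(w,q)$, since $z$ is a subvector of $w$. By (1), a pair with defect zero has $w\in W$.

*Claim.* If $q\in\mathbb Z$ and $\bar w\in U+qG\tau$, then there is an integral $w\in U+qG\tau$ with
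$$\lfloor\bar w\rfloor\le w\le\lceil\bar w\rceil,\qquad w(N)\le\bar w(N),\qquad\|\delta(w,q)-\delta(\bar w,q)\|_\infty\le\gamma .$$

To prove this, let $Q=\{w\in U+qG\tau:\lfloor\bar w\rfloor\le w\le\lceil\bar w\rceil\}$. This polytope is integral by Step 2. Let $v$ be a vertex minimizing $v(N)$ in the slice $\{w\in Q:\delta(w,q)=\delta(\bar w,q)\}$.

The slice is defined by at most $d$ independent equations. Hence the smallest face $Q'$ of $Q$ containing $v$ has dimension at most $d$. Choose a vertex $w$ of $Q'$ with $w(N)\le v(N)\le\bar w(N)$.

The direction space of $Q'$ consists of the vectors of $U$ that vanish wherever $v$ is integral. By (F1), $v-w$ is a conformal combination of at most $d$ circuits of $U$. The coefficients are at most $1$, because $\|v-w\|_\infty\le1$. Step 3 now proves the claim.

**Step 5: cancelling the defect.** Put $q_j=2^{\ell-j}$ for $0\le j\le\ell$, and let
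$$\bar w=\frac1C\sum_{k\in I_1}t^k .$$
Then $\bar w=F_1z$ with all $z_k=\tau/C$, so $\Sigma z=q_0\tau$. By (1), $\bar w\in U+q_0G\tau$, with defect zero.

Apply the claim to $(\bar w,q_0)$ to get $w^0$. For $j<\ell$, apply it to $(w^j/2,q_{j+1})$ to get $w^{j+1}$. By induction,
$$w^0\ge w^1\ge\dots\ge w^\ell\ge0,\qquad w^j_e\ge q_j,\qquad\|\delta(w^j,q_j)\|_\infty\le2\gamma .$$
Also $w^{j+1}_e\le\lceil w^j_e/2\rceil<w^j_e$ for $j<\ell$.

The defects lie in $\frac1\nu\mathbb Z^E\cap\operatorname{im}G$, and vectors of $\operatorname{im}G$ are determined by at most $r$ fixed coordinates. So the $\ell+1$ defects take at most $(4\gamma\Delta+1)^r=\ell$ values.

Choose $j<j'$ with equal defects, and put $y=w^j-w^{j'}$. Then $y\in W_+$ is integral, $y_e\ge1$, and $y\le w^0\le\lceil\bar w\rceil$. Finally, $y_e\le2^\ell\Delta\le B$ and $y(N)\le w^0(N)\le2^\ell r\le B$. ∎

## 4. Making the terminals integral

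Call $(W,e)$ *acyclic* if every nonzero $y\in W_+$ has $y_e>0$. Call $N\subseteq E\setminus\{e\}$ a *terminal set* if $y\in W$ and $y_N=0$ imply $y_e=0$.

**Lemma 5.** *For all positive integers $\Delta,R$ there are $\varepsilon>0$ and $B$ with the following property.*

*Let $W$ be $\Delta$-modular, let $(W,e)$ be acyclic, let $N$ be a terminal set, and put $H=E\setminus(N\cup\{e\})$. Suppose that $x\in W_+$ has $x_e=1$, $x(N)\le R$ and $x_i\le\varepsilon$ for all $i\ne e$. Then there are $y,y'\in W_+$ that agree on $N\cup\{e\}$, such that $y'$ is integral and*
$$y_N\in\{0,1\}^N,\qquad y(N)\le B,\qquad1\le y_e\le B,\qquad y_H\le1 .$$

*Proof.* Put $a=2\Delta R$ and $r=2\Delta a$. Take $B$ from Lemma 4, put $C=\Delta B$, and take the corresponding $M$. Let $h=2\Delta arM$ and $[h]=\{1,\dots,h\}$. We choose $\varepsilon$ in Step 2.

**Step 1: small certificates.** For every $J\subseteq N$ we fix a set $D(J)\subseteq H$ with $|D(J)|\le\Delta|J|$ and the following property.

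> **(C)** If some $y\in W_+$ has $y_N=\mathbf 1_J$ and $y_{D(J)}\le1$, then some $y\in W_+$ has $y_N=\mathbf 1_J$ and $y_H\le1$.

If the conclusion of (C) holds, take $D(J)=\emptyset$. Otherwise Farkas' lemma gives $\pi\in W^\perp$ with
$$\pi_e\le0\qquad\text{and}\qquad\pi(J)+\sum_{i\in H}\max(\pi_i,0)<0 .$$
The last expression is additive over conformal decompositions, so we may take $\pi$ to be a cocircuit.

Put $D(J)=\{i\in H:\pi_i>0\}$. This set has at most $-\pi(J)\le\Delta|J|$ elements. A vector $y$ satisfying the hypothesis of (C) would have $\pi\cdot y<0$, which is impossible. So (C) holds.

**Step 2: sampling and prices.** Write $x=\sum_c\lambda_cc$ as a positive combination of nonnegative circuits. Each has $1\le c_e\le\Delta$, so $\sum_c\lambda_c\ge1/\Delta$. The circuits with $c(N)>a$ have total coefficient at most $R/a=1/(2\Delta)$.

Draw $c^1,\dots,c^h$ independently from the remaining circuits, with probabilities proportional to $\lambda_c$. Then $\mathbb E\,c^k\le2\Delta x$.

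Let $N_k=N\cap\operatorname{supp}c^k$, so that $|N_k|\le a$. For $S\subseteq[h]$ define
$$N_S=\bigcup_{k\in S}N_k,\qquad D_S=\bigcup_{J\subseteq N_S}D(J).$$
Always $|D_{[h]}|\le\Gamma:=2^{ah}\Delta ah$. Give coordinate $i$ the deterministic *price*
$$\omega_i=\Pr[i\in D_{[h]}].$$
Then $\omega_e=0$ and $\omega(E)\le\Gamma$.

For $b\in\mathbb R^N$, consider the polyhedron $\{y\in W_+:y_N=b\}$. If it is nonempty, let $\operatorname{opt}(b)$ be its lexicographically smallest point among those minimizing $\omega\cdot y$. This point is a vertex.

Put $u=\sum_kc^k$ and $\eta=\big(4\cdot2^h(\Delta+1)^{ah}\big)^{-1}$. Consider three events.

* **(E1)** The sets $N_1,\dots,N_h$ are pairwise disjoint.
* **(E2)** $\omega\cdot u\le\eta/\Delta$.
* **(E3)** For every $S\subseteq[h]$ and every $b\in\{0,\dots,\Delta\}^N$ supported in $N_S$: if $\operatorname{opt}(b)$ exists and its support has total price at most $\eta$, then this support is disjoint from $D_{[h]\setminus S}$.

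Event (E1) fails with probability at most $2\Delta ah^2\varepsilon$. By Markov's inequality, (E2) fails with probability at most $2\Delta^2h\Gamma\varepsilon/\eta$.

For (E3), fix $S$ and condition on the samples indexed by $S$. There are at most $(\Delta+1)^{ah}$ vectors $b$ to consider. The set $D_{[h]\setminus S}$ is independent of these samples, and contains each $i$ with probability at most $\omega_i$. So each $b$ causes failure with probability at most $\eta$. By the union bound, (E3) fails with probability at most $1/4$.

Choose $\varepsilon$, depending only on $\Delta$ and $R$, so that the first two failure probabilities are also at most $1/4$. Fix an outcome in which all three events hold.

**Step 3: the cheapest face.** Let $u^*=\operatorname{opt}(u_N)$ and $X=\operatorname{supp}u^*$. We record three properties.

1. The map $y\mapsto y_{N\cap X}$ is injective on $W|X$, because $u^*$ is a vertex.
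2. We have $\omega(X)\le\eta$. Indeed, the nonzero entries of $u^*$ are at least $1/\Delta$ by (F2), and $\omega\cdot u^*\le\omega\cdot u\le\eta/\Delta$.
3. Every $t\in W_+$ supported in $X$ equals $\operatorname{opt}(t_N)$. Otherwise, for small $\theta>0$, the point $u^*+\theta(\operatorname{opt}(t_N)-t)$ would be feasible and preferred to $u^*$.

Write $u^*=\sum_t\mu_tt$ as a positive combination of nonnegative circuits. Since $N$ is a terminal set, $u^*_e=u_e\ge h$. Hence $\sum_t\mu_t\ge h/\Delta$. Since $u^*(N)\le ah$, the circuits with $t(N)\le r$ have total coefficient at least
$$\frac h\Delta-\frac{ah}r=\frac{h}{2\Delta}=arM.$$

Each of these circuits meets at least one and at most $r$ of the sets $N_k$. The circuits meeting a given $N_k$ have total coefficient at most $u(N_k)\le a$. We can therefore choose $t^1,\dots,t^M$ among them greedily, so that no set $N_k$ is met by two of the chosen circuits. Each has $t^k_e\ge1$ by acyclicity.

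Apply Lemma 4 in $W|X$ and extend by zeros. We obtain an integral $y'\in W_+$ with
$$1\le y'_e\le B,\qquad y'(N)\le B,\qquad y'\le\Big\lceil\frac1C\sum_kt^k\Big\rceil .$$
On $N$ we have $\sum_kt^k\le\Delta\le C$. Hence $y'_N=\mathbf 1_J$ for some $J\subseteq N_{[h]}$ with $|J|\le B$.

**Step 4: large entries of $y'$ avoid the certificate.** Let $S'=\{k:N_k\cap J\ne\emptyset\}$, so that $|S'|\le B$. Suppose that $i\in H$ and $y'_i\ge2$. Then $\sum_kt^k_i>C=\Delta B$, so more than $B$ of the chosen circuits contain $i$ in their support. At most $B$ of them meet $N_{S'}$.

Thus some chosen circuit $t$ has $t_i>0$ and has $t_N$ supported in $N_{[h]\setminus S'}$. By properties 2 and 3, event (E3) applies to $b=t_N$ and $S=[h]\setminus S'$. It gives $i\notin D_{S'}$, and hence $i\notin D(J)$.

So $y'\le1$ on $D(J)$. By (C), there is $y\in W_+$ with $y_N=\mathbf 1_J$ and $y_H\le1$. Finally, $y_e=y'_e$ because $N$ is a terminal set. ∎

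## 5. Rounding the other coordinates

The next lemma says that only cocircuits of small weight can obstruct rounding.

**Lemma 6.** *Let $V\subseteq\mathbb R^H$ be $\Delta$-modular with $V_+=\{0\}$. Let $x\in[0,\varepsilon]^H$ and $y'\in\mathbb Z^H$. Let $\alpha,\beta\ge0$ satisfy $(\Delta+1)\beta\varepsilon\le1$. Suppose that for every cocircuit $\sigma$ of $V$:*

1. *$|\sigma\cdot x|\le\alpha$ and $|\sigma\cdot y'|\le\beta$;*
2. *if $x(\operatorname{supp}\sigma)\le(\Delta+2)(\alpha+1)$, then $\sigma\in\{0,\pm1\}^H$.*

*If $Q=(y'+V)\cap[0,1]^H$ is nonempty, then it contains an integer point.*

*Proof.* Since $V_+=\{0\}$, Gordan's theorem gives a strictly positive vector in $V^\perp$. By (F1), there are nonnegative cocircuits $\rho^1,\rho^2,\dots$ whose supports cover $H$. Order $H$ by the index of the first support containing each element, breaking ties arbitrarily. Let $y$ be the lexicographically largest point of $Q$. Note that $\sigma\cdot y=\sigma\cdot y'$ for all $\sigma\in V^\perp$.

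Suppose that $y$ is not integral, and let $i$ be its first fractional coordinate. Let $\rho^k$ be the first cocircuit containing $i$ in its support. Put
$$D=\operatorname{supp}\rho^k,\qquad\rho=\rho^1+\dots+\rho^{k-1},\qquad Z=\operatorname{supp}\rho .$$
Every element of $Z$ precedes $i$, and every element preceding $i$ lies in $Z\cup D$. By assumption 1, $x(D)\le\alpha$ and $y(D)\le\beta$.

Call $\sigma\in V^\perp$ *blocking* if $\sigma_i>0$ and, for every $j$ after $i$,
$$\sigma_j>0\ \Rightarrow\ y_j=0,\qquad\qquad\sigma_j<0\ \Rightarrow\ y_j=1 .$$
The coordinate $y_i$ cannot be increased within $Q$ while the earlier coordinates stay fixed. By Farkas' lemma, a blocking vector exists.

Two operations preserve this property: adding any real multiple of $\rho$, and passing to a conforming cocircuit whose support contains $i$. So there is a blocking cocircuit $\sigma$ with $\sigma_Z\le0$.

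Let $S=\{j\notin Z\cup D:\sigma_j<0\}$. All elements outside $Z\cup D$ come after $i$. Therefore
$$-\beta\le\sigma\cdot y\le\Delta\,y(D)-|S| .$$
This gives $|S|\le(\Delta+1)\beta$, and so $x(S)\le1$.

Now add a large multiple of $\rho$ to $\sigma$, making it nonnegative on $Z$. Pass to a conforming blocking cocircuit $\sigma'$. Its negative entries lie in $S\cup D$, which has $x$-weight at most $\alpha+1$. Since $\sigma'\cdot x\le\alpha$, the set of its positive entries has $x$-weight at most $\alpha+\Delta(\alpha+1)$. Thus
$$x(\operatorname{supp}\sigma')\le(\Delta+2)(\alpha+1).$$

By assumption 2, $\sigma'_i=1$. All other coordinates of $y$ in $\operatorname{supp}\sigma'$ are integers, and $\sigma'\cdot y=\sigma'\cdot y'$ is an integer. Hence $y_i$ is an integer, a contradiction. ∎

## 6. Proof of Theorem 3

We first treat vectors whose other coordinates are at most $1$.

**Lemma 7.** *For every $\Delta$ there is an integer $K$ with the following property. Let $W$ be $\Delta$-modular, and let $x\in W_+$ have $x_e\ge K$ and $x_i\le1$ for all $i\ne e$. Then there is an integral $y\in W_+$ with $1\le y_e\le K$ and $y\le\lceil x\rceil$.*

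*Proof.* Rescale so that $x_e=1$ and $x_i\le\varepsilon:=1/K$ for $i\ne e$. It suffices to find $y$ supported in $\operatorname{supp}x$ with entries in $\{0,1\}$ outside $e$.

If some nonzero $v\in W_+$ has $v_e=0$ and is supported in $\operatorname{supp}x$, subtract from $x$ the largest multiple of $v$ that keeps it nonnegative. This shrinks the support. Repeat as long as possible, and then restrict $W$ to $\operatorname{supp}x$. Now $x$ is strictly positive and $(W,e)$ is acyclic. The case $E=\{e\}$ is trivial, so assume $E\ne\{e\}$.

By Gordan's theorem, some $\pi\in W^\perp$ is positive on $E\setminus\{e\}$. Since $\pi\cdot x=0$, we have $\pi_e<0$. Take a cocircuit $\rho$ conforming to $\pi$ with $\rho_e<0$. Then $N=\operatorname{supp}\rho\setminus\{e\}$ is a terminal set, and $x(N)\le|\rho_e|\le\Delta$.

We now enlarge $N$. Define
$$\theta(R)=(\Delta+2)\big(\Delta(R+1)+1\big),\qquad R_0=\Delta,\qquad R_{j+1}=R_j+\theta(R_j).$$
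At stage $j$ we have a terminal set $N$ with $x(N)\le R_j$. Put $H=E\setminus(N\cup\{e\})$ and $V=W|H$. If $V$ has a cocircuit $\sigma$ with
$$\|\sigma\|_\infty\ge2\qquad\text{and}\qquad x(\operatorname{supp}\sigma)\le\theta(R_j),$$
add its support to $N$ and go to stage $j+1$.

By (F4), each such step divides $\Delta(V)$ by at least two. So the process stops at some stage $j\le\log_2\Delta$. Put $R=R_j$.

If $K$ is large enough, Lemma 5 gives vectors $y,y'$ and a bound $B=B(\Delta,R)$. We check the assumptions of Lemma 6 for $V$, $x_H$ and $y'_H$. Acyclicity gives $V_+=\{0\}$.

Let $\sigma$ be a cocircuit of $V$. Extend it to a vector of $W^\perp$, and take a conforming cocircuit $\pi$ of $W$ with $\pi_H\ne0$. By minimality and primitivity of $\sigma$, the vector $\pi_H$ is a positive integer multiple of $\sigma$. Hence every $w\in W_+$ satisfies
$$|\sigma\cdot w_H|\le|\pi_H\cdot w_H|\le\Delta\,(w(N)+w_e).$$
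So assumption 1 holds with $\alpha=\Delta(R+1)$ and $\beta=2\Delta B$. Assumption 2 is our stopping condition. The polytope $Q$ contains $y_H$.

If $K\ge2\Delta(\Delta+1)B$, Lemma 6 gives a point $\hat y\in(y'_H+V)\cap\{0,1\}^H$. Replacing $y'_H$ by $\hat y$ in $y'$ gives the required vector.

Only the values $R_j$ with $j\le\log_2\Delta$ can occur. Hence one $K=K(\Delta)$ meets all the requirements. ∎

*Proof of Theorem 3.* Put $f(\Delta)=(\Delta+1)K$. All constants above are computable, so $f$ is computable. We first show:

> **(∗)** If $x\in W$ and $|x_e|\ge K$, there is an integral $y\in W$ with $y\sqsubseteq\langle x\rangle$ and $1\le|y_e|\le K$.

Write $W=\ker A$, and change the signs of columns so that $x\ge0$. Replace each column $i\ne e$ by $\max(1,\lceil x_i\rceil)$ copies, and split $x_i$ equally among them. These operations preserve $\Delta$-modularity. Apply Lemma 7 and add up the copies. This proves (∗).

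For the theorem, again assume $x\ge0$. Among the integral $z\in W$ with $0\le z\le\lceil x\rceil$, choose one with $z_e$ largest. If $x_e-z_e\ge K$, apply (∗) to $x-z$. Each coordinate of $z+y$ lies between $z_i$ and one of $\lfloor x_i\rfloor,\lceil x_i\rceil$, so $z+y$ contradicts the choice of $z$. Therefore $z_e>x_e-K\ge\Delta K$.

Apply (∗) to $z$, subtract the resulting vector, and repeat. This gives integral $y^1,\dots,y^\Delta\in W_+$ with $1\le y^j_e\le K$ and $\sum_jy^j\le z$.

Two of the $\Delta+1$ partial sums, including the empty one, are congruent modulo $\Lambda$. Their difference $y\in\Lambda$ satisfies $0\le y\le\lceil x\rceil$ and $1\le y_e\le\Delta K<f(\Delta)$. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

**Proximity.** Both programs can be written as the maximization of a linear function $\varphi$ over
$$\{x\in z^0+W:\ l\le x\le u\},$$
where $W$ is $\Delta$-modular, $z^0$ is integral, and the bounds are integral or infinite. In (b), take $W=\ker A$ and any integer solution $z^0$. In (a), take $z^0=0$ and let $W$ be the column space of $\binom AI$.

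Let $x$ be a fractional optimum and $z$ an integer optimum. Suppose that $|x_e-z_e|\ge f(\Delta)$ for some $e$. Theorem 3 gives an integral $y\in W$ with $y\sqsubseteq\langle x-z\rangle$ and $1\le|y_e|<f(\Delta)$.

The point $z+y$ is feasible, because each of its coordinates lies between $z_i$ and one of $\lfloor x_i\rfloor,\lceil x_i\rceil$. The point $x-\theta y$ is feasible for small $\theta>0$. Optimality of $z$ and $x$ forces $\varphi(y)=0$, so both new points are optimal.

* Given $x$, choose $z$ to minimize $\sum_i\lfloor|x_i-z_i|\rfloor$. Passing to $z+y$ increases no term and decreases the term of $e$. This is a contradiction.
* Given $z$, choose $x$ to minimize $\|x-z\|_1$. Then $x-\theta y$ is closer to $z$, again a contradiction.

In both cases, therefore, $\|x-z\|_\infty<f(\Delta)$.

**Graver elements.** Suppose that an integral $g\in\ker A$ has $|g_e|\ge f(\Delta)$. Theorem 3 gives an integer kernel vector $y\sqsubseteq g$ with $0<|y_e|<|g_e|$. So $g$ is not in the Graver basis.

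**Width.** The lattice $A\mathbb Z^n$ has index at most $\Delta$ in the integer points of the column space of $A$, since this index is the gcd of the maximal minors.

Take a minimal subsystem of $Ax\le b$ with no integer solution, and let $a_e^\top x\le b_e$ be one of its inequalities. The other inequalities of the subsystem have integer solutions, and all of them satisfy $a_e^\top z\ge b_e+1$. Choose such a solution $z$ with $a_e^\top z$ smallest.

Suppose that $Ax\le b$ and $a_e^\top z-a_e^\top x\ge f(\Delta)$. Apply Theorem 3 to $A(x-z)$ with $\Lambda=A\mathbb Z^n$. It gives $y\in\mathbb Z^n$ with $Ay\sqsubseteq\langle A(x-z)\rangle$ and $a_e^\top y<0$. As above, $z+y$ satisfies the other inequalities of the subsystem. This contradicts the choice of $z$.

Hence every point of the polyhedron satisfies
$$b_e+1-f(\Delta)<a_e^\top x\le b_e .$$
The row $a_e$ is nonzero because $a_e^\top z>a_e^\top x$. ∎

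### Proof of Proposition 2

Take variables $x_1,\dots,x_{2k},t$, and put $x_0=0$. Maximize $x_{2k}+4kt$ subject to
$$x_i-x_{i-1}\le(-1)^it\quad(1\le i\le2k),\qquad t\ge0,\qquad2t\le1 .$$

To compute $\Delta$, temporarily replace the row $2t$ by $t$, and append the identity matrix. Make the unimodular substitution $u_i=x_i+t$ for odd $i$ and $u_i=x_i$ for even $i$. Each row now has at most one entry $1$, at most one entry $-1$, and zeros elsewhere. So all maximal minors lie in $\{0,\pm1\}$. Because the identity was appended, the modified constraint matrix is totally unimodular. Restoring the row $2t$ gives $\Delta=2$.

Every fractional optimum has $t=\frac12$ and $x_{2k}=0$. Every pure integer optimum has $t=0$ and $x_{2k}=0$.

Now require only $x_1,\dots,x_{2k}$ to be integral. For $t=0$ the best value is $0$. For $0<t\le\frac12$, the constraints become $x_i-x_{i-1}\le-1$ for odd $i$ and $x_i-x_{i-1}\le0$ for even $i$. The best value is then $-k+4kt$. Hence every mixed-integer optimum has $t=\frac12$ and $x_{2k}=-k$. ∎
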